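# σ-finite invariant densities for smooth interval maps: Martens' conjecture is false

Claude

*Autonomous unpublished manuscript*

**Abstract.** Martens conjectured in 1992 that some conservative quadratic map has no σ-finite absolutely continuous invariant measure. We prove the opposite for every $C^2$ interval map with non-flat critical points: on its conservative part, Lebesgue measure is equivalent to a σ-finite invariant measure. Nothing is assumed about the critical orbits. On each interval attractor the measure is pointwise dual ergodic. Every transitive map in this class preserves a σ-finite measure equivalent to Lebesgue measure.

## 1. Introduction

Let $I$ be a compact interval, and write $\lambda$ or $|\cdot|$ for Lebesgue measure. A $C^2$ map $f:I\to I$ belongs to $C^2_{\rm nf}$ if it has finitely many critical points and, near each critical point $c$,
$$|f(x)-f(c)|=|\varphi_c(x)|^{\ell_c}$$
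for some $\ell_c>1$ and some local $C^2$ diffeomorphism $\varphi_c$. Turning points and inflection points are both allowed.

An *acim* is a nonzero σ-finite invariant measure that is absolutely continuous with respect to $\lambda$. Its density is an a.e. finite fixed point of the transfer operator
$$\mathcal L\phi(x)=\sum_{f(y)=x}\frac{\phi(y)}{|f'(y)|}.$$

### Previous results

Finite acims exist under growth conditions along the critical orbits, for example those of [BRSS]. Johnson [J] showed that a conservative quadratic map need not have a finite acim.

Hofbauer and Keller [HK] constructed a σ-finite acim for conservative S-unimodal maps whose critical orbit stays in a Cantor set. Martens [M1] extended this to transitive multimodal maps with negative Schwarzian derivative whose critical orbits lie in a closed invariant null set. For the remaining case, that of a dense critical orbit, he proposed the following.

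> **Conjecture** [M1]. There exist conservative quadratic maps on the interval not having σ-finite absolutely continuous invariant measures.

Al-Khal, Bruin and Jakobson [ABJ] constructed examples with a dense critical orbit and an acim that is infinite on every interval. In their setting they also proved a dichotomy: the invariant measure is either σ-finite or infinite on every set of positive Lebesgue measure. Bruin and Oprocha [BO, §2] record the general question as open, and I know of no later resolution.

Neighbouring classes do contain maps without an acim. This happens for some smooth circle diffeomorphisms [K], for some $C^1$ expanding circle maps [BH], and for all $C^3$ multicritical circle homeomorphisms without periodic points [FG].

### New results

An *interval attractor* is a finite union $X=f(X)$ of nondegenerate compact intervals in which almost every orbit is dense.

**Theorem A.** *Let $X$ be an interval attractor of $f\in C^2_{\rm nf}$. Then $f$ has a σ-finite invariant measure $\mu=h\lambda$ equivalent to $\lambda|_X$. It is conservative, ergodic and unique up to a scalar. There are constants $a_n\to\infty$ such that, for every $\phi\in L^1(X,\lambda)$,*
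$$\frac1{a_n}\sum_{k=0}^{n-1}\mathcal L^k\phi\ \longrightarrow\ h\int\phi\,d\lambda\qquad\text{a.e. on }X.\tag{1}$$

**Theorem B.** *Let $f\in C^2_{\rm nf}$.*

1. *The restriction of $\lambda$ to the conservative part of $f$ is equivalent to a σ-finite invariant measure.*
2. *If $f$ has a repelling periodic point, then $f$ has an acim.*
3. *If $f$ is topologically transitive, then $f$ has an acim equivalent to $\lambda$.*

Part 1 disproves Martens' conjecture. By part 2, **every quadratic map $x\mapsto ax(1-x)$ with $1<a\le4$ has an acim**. For $a\le1$ there is trivially none, because $\bigcap_n f^n[0,1]=\{0\}$. Section 9 gives an application to the Li–Yorke tuples studied in [BO].

### Method

We use the canonical induced map of a nice couple. This construction is due to Przytycki and Rivera-Letelier [PR] and builds on Martens' nice intervals [M2]. Induced Markov maps for $C^3$ multimodal maps were constructed in [BJ].

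Spreading the invariant probability of the induced map along orbits gives an $f$-invariant measure $\mu$. The difficulty is to show that $\mu$ is σ-finite, since nothing is known about the tail of the inducing time.

We do not estimate that tail. Instead we show that an excursion of the induced map, however long it lasts, crosses on average only an exponentially small part of the cylinders of level $n$ (Proposition 6.1). Because there are only finitely many critical orbits, a Borel–Cantelli argument then produces sets of finite measure that exhaust the space.

## 2. Standard facts

An interval $H$ is *$\xi$-well inside* $T$ if both components of $T\setminus H$ have length at least $\xi|H|$. An open interval is *nice* if the forward orbits of its endpoints never enter it. The *distortion* of $g$ on $H$ is $\sup_{x,y\in H}|g'(x)/g'(y)|$. "Repelling" always means hyperbolic repelling.

Let $f\in C^2_{\rm nf}$. Images and preimages of null sets are null. We use the following published results.

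**(F1) Koebe principle** ([SV, Proposition 2]; see also [BJ, §2.3]). There is a nondecreasing function $Q$, with $Q(\varepsilon)\to0$ as $\varepsilon\to0$, such that the following holds. If $H\subset T$, $f^n|_T$ is a diffeomorphism and $f^nH$ is $\xi$-well inside $f^nT$, then the distortion of $f^n$ on $H$ is at most
$$\Big(\frac{1+\xi}{\xi}\Big)^2\exp\Big(Q\big(\max_{i<n}|f^iT|\big)\sum_{i<n}|f^iH|\Big).$$

**(F2) Real bounds** [SV, Theorem A]. There is $\xi_0=\xi_0(f)>0$ with the following property. Let $c$ be a recurrent nonperiodic turning point and $I_0\ni c$ a small nice interval. Let $I_{j+1}$ be the first return domain of $I_j$ containing $c$. If the first return of $c$ to $I_j$ lies outside $I_{j+1}$, then $I_{j+2}$ is $\xi_0$-well inside $I_{j+1}$.

**(F3) Attractors** ([SV, Theorem E]; see [BJ, §2.2]). For a.e. $x$, the set $\omega(x)$ is a periodic orbit, one of finitely many interval attractors, or one of finitely many Cantor sets of measure zero.

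**(F4) Periodic orbits** [MS, Chapter IV]. All periodic orbits of sufficiently large period are repelling.

**(F5) Transitivity** (see [R, Chapter 2]). Suppose $f$ is transitive on an invariant finite union $X$ of nondegenerate compact intervals. Then periodic points are dense in $X$. There is a finite set $Z$ such that $\bigcup_nf^nT\supset X\setminus Z$ for every nondegenerate interval $T\subset X$.

**(F6) Infinite ergodic theory** [A, Chapters 1 and 2]. The conservative part of a nonsingular map is $\{\sum_n\mathcal L^n\phi=\infty\}$ for any positive integrable $\phi$. If the measure is σ-finite and invariant, it is also $\{\sum_n\phi\circ f^n=\infty\}$. A conservative ergodic map has at most one acim up to a scalar. For such a map, and for $\phi,\psi\in L^1$ with $0\le\psi\not\equiv0$,
$$\sum_{k<n}\mathcal L^k\phi\Big/\sum_{k<n}\mathcal L^k\psi\ \to\ \int\phi\Big/\int\psi\quad\text{a.e.}$$

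Through Section 7 we fix an interval attractor $X$. After extending $f$ and rescaling, we may assume that $|I|=1$, $X\subset\operatorname{int}I$ and $f(\partial I)\subset\partial I$. Let $b$ be the number of critical points.

If $T\subset\operatorname{int}I$ is an open interval, each component $U$ of $f^{-n}T$ is then an open interval with $f^n(\partial U)\subset\partial T$. If $U$ contains no critical point of $f^n$, it is mapped diffeomorphically onto $T$.

**Lemma 2.1.** *For every $\varepsilon>0$ there is $\delta>0$ such that, if $T\subset X$ is an interval shorter than $\delta$, then all components of all the sets $f^{-n}T$ are shorter than $\varepsilon$.*

*Proof.* Otherwise, by compactness, some fixed nondegenerate interval has arbitrarily short iterates contained in $X$. One of these iterates contains two distinct periodic points, so the lengths of all later iterates are bounded below. This is a contradiction. ∎

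**Lemma 2.2.** *For each $\xi>0$ there is $\xi'>0$, with $\xi'\to\infty$ as $\xi\to\infty$, such that the following holds. Let $U_0,\dots,U_t\subset\operatorname{int}I$ be open intervals, where $U_i$ is a component of $f^{-1}U_{i+1}$. Suppose that $t=1$ or that the $U_i$ are pairwise disjoint. If $H$ is $\xi$-well inside $U_t$, then each component of $U_0\cap f^{-t}H$ is $\xi'$-well inside $U_0$.*

*Proof.* Let $\ell$ be the largest critical order. For adjacent intervals $H_0,S$ with $r=|S|/|H_0|$, non-flatness gives
$$|fS|\le Cr(1+r)^{\ell-1}|fH_0|.$$
Applying this to the two components $S$ of $U_0\setminus H_0$ proves the case $t=1$.

A disjoint sequence splits into at most $b$ single steps and at most $b+1$ diffeomorphic stretches. For a stretch, enlarge $H$ by $\xi|H|/2$ on each side. By (F1), the distortion on the preimage of the enlarged interval is bounded, uniformly for $\xi\ge1$. This gives the conclusion for a stretch, and the lemma follows by composition. ∎

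## 3. The induced map

### A folded base interval

No iterate $f^r$ is injective on a nondegenerate interval in $X$ whose endpoints it fixes. Otherwise it would be an increasing homeomorphism of that interval with dense periodic points. It would then be the identity there, contradicting transitivity.

Hence $X$ has only finitely many periodic points of each period. Also, on every nondegenerate subinterval of $X$ some iterate fails to be injective. No critical point in $X$ is periodic, since it would be attracting.

By (F4) and (F5) we can choose a repelling periodic orbit $O\subset\operatorname{int}X\setminus Z$ that meets no critical orbit. Fix $p\in O$ and an open interval $\Omega\subset X$ around $p$ on which the local inverse of the period map is a contraction. The preimages of $p$ are dense in $X$, and their orbits contain no critical point. Therefore:

$(*)$ *Every open interval in $X$ contains an interval that is mapped diffeomorphically onto $\Omega$ by a positive iterate of $f$.*

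Let $k\ge0$ be minimal such that $f^{k+1}$ is not injective on $\Omega$. Choose $z\in\Omega$ such that $c=f^kz$ is a turning point. Then $c\in\operatorname{int}X$, and neither $c$ nor $z$ is periodic.

Near $z$ there is an involution $\iota$ that exchanges the two sides of $z$ and satisfies $f^{k+1}\circ\iota=f^{k+1}$. Since $|Df^{k+1}(x)|$ is comparable to a power of $|x-z|$, the map $\iota$ is Lipschitz, say with constant $M$.

**Lemma 3.1.** *There are $\xi>0$ and arbitrarily small open intervals $\hat Y\supset Y\ni z$ such that:*

- *$Y$ is $\xi$-well inside $\hat Y$, and $\iota Y=Y$;*
- *$f^j(\partial Y)\cap\hat Y=\emptyset$ for all $j\ge1$;*
- *both endpoints of $Y$ are eventually mapped into $O$.*

*Proof.* It suffices to find such pairs around $c$, with the inner interval symmetric for the fold of $f$ at $c$. Their preimages under the local homeomorphism $f^k$ then have the required properties, by $k$ applications of Lemma 2.2.

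For large $m$, the component $I_0$ of $I\setminus f^{-m}O$ containing $c$ is a small nice interval whose closure misses $O$. Recall that the endpoints of a return domain of a nice interval are mapped to the boundary of that interval and never return to it.

Suppose $c$ is not recurrent. We may assume that $c$ never returns to $I_0$. The return domains are dense in $I_0$, and none has $c$ in its closure. So they have endpoints $a\ne c$ arbitrarily near $c$. Take $I_0$ as the outer interval, and the symmetric interval with endpoint $a$ as the inner one.

Suppose $c$ is recurrent, and define $I_j$ as in (F2). If for every $j$ the first return of $c$ to $I_j$ lay in $I_{j+1}$, then $T=\bigcap_j\overline{I_j}$ would satisfy $f^rT\subset T$ for some $r\ge1$. As $c$ is not periodic, $T$ would be nondegenerate. It would contain a preimage of $O$, and hence a point of $O$, which is impossible. So (F2) applies for some $j$, and we take the pair $I_{j+1}\supset I_{j+2}$. ∎

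Set
$$K=2\Big(\frac{1+\xi}{\xi}\Big)^2,\qquad n_0=\lceil2K^2M\rceil,\qquad S=1+2Kn_0,\qquad\theta=2^{-1/n_0}.$$
Choose $\varepsilon_0>0$ with $Q(\varepsilon_0)S\le\log2$. Using Lemma 2.1, fix a pair from Lemma 3.1 so small that:

- $\hat Y\subset\Omega$, and all components of all the sets $f^{-n}\hat Y$ are shorter than $\varepsilon_0$;
- $z$ is the only critical point of $f^{k+1}$ in $\hat Y$, and $f^j\hat Y\cap\hat Y=\emptyset$ for $1\le j\le k$.

### Good times and cylinders

A *pull-back of order $m\ge0$* is a component $W$ of $f^{-m}Y$. Let $\hat W$ be the component of $f^{-m}\hat Y$ containing $W$. We call $W$ *good* if $f^m:\hat W\to\hat Y$ is a diffeomorphism. An integer $m\ge1$ is a *good time* for $x$ if $x$ lies in a good pull-back of order $m$.

**(G1)** *If pull-backs $W,W'$ of orders $m<m'$ intersect, then $\hat W'\subset W$.*

Indeed, $f^{m'}(\partial W)\subset f^{m'-m}(\partial Y)$ misses $\hat Y$. It follows that a pull-back determines its order, which we write $\operatorname{ord}W$. It also follows that all points of $W$ have the same good times up to $\operatorname{ord}W$.

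**(G2)** *If $m$ is good for $x$ and $0\le t<m$, then $m-t$ is good for $f^tx$.*

This is immediate from the definition.

**(G3)** *If $m$ is good for $x$ and $m'$ is good for $f^mx$, then $m+m'$ is good for $x$.*

Indeed, by (G1) the pull-back $V\ni f^mx$ of order $m'$ satisfies $\hat V\subset Y$.

**(G4)** *For $x\in Y$, the points $x$ and $\iota x$ have the same good times.*

Indeed, a good time $m$ exceeds $k$, so $f^m\circ\iota=f^m$. The corresponding $\hat W$ lies in $Y\setminus\{z\}$, where $\iota$ is a diffeomorphism.

Let $\tau=\tau_1<\tau_2<\cdots$ be the successive good times of a point, let $\tau_0=0$, and put $F=f^\tau$. By (G2) and (G3), $F^n=f^{\tau_n}$.

A good pull-back has *rank $n$* if its order equals $\tau_n$ on it. Distinct good pull-backs of the same rank are disjoint. An *$n$-cylinder* is a good pull-back of rank $n$ contained in $Y$. Thus the $n$-cylinders are the domains of the branches of $F^n$ in $Y$, and each is mapped onto $Y$.

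## 4. Chains are thin

For $x\in I$ and $e\ge0$, define the *chain*
$$\mathcal C(x,e)=\{W\text{ good}:\ \operatorname{ord}W\le e,\ \ f^{\,e-\operatorname{ord}W}(x)\in W\}.$$
A chain has at most one member of each order.

**Proposition 4.1.**

1. *For every good $W$, the map $f^{\operatorname{ord}W}$ has distortion at most $K$ on $W$. If $g:Y\to W$ is its inverse, then $\log|g'|$ is Lipschitz, with a constant independent of $W$.*
2. *The $n$-cylinders in any one chain have total length at most $2\theta^n|Y|$.*

*Proof.* We prove the distortion bound and part 2 together. Assume the distortion bound for all orders at most $N$; it is trivial for $N=0$. Let $s_n$ be the supremum, over all $x$ and all $e\le N$, of the total length of the $n$-cylinders in $\mathcal C(x,e)$, divided by $|Y|$. Clearly $s_n\le1$.

*Step 1: $ns_n\le KM$.* Let $J$ be an $n$-cylinder of the chain. For $0\le i<n$, let $J_i\supset J$ be the $i$-cylinder containing it, and put
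$$J^{(i)}=(F^i|_{J_i})^{-1}\big(\iota F^iJ\big).$$
By (G4), this is an $n$-cylinder of the same order as $J$. By the inductive assumption, $|J^{(i)}|\ge|J|/(KM)$.

The cylinder $J^{(i)}$ lies in $J_i$ but not in the $(i+1)$-cylinder containing $J$. Different members of the chain have different orders. So the $J^{(i)}$, over all $J$ and $i$, are distinct $n$-cylinders and hence disjoint. Summing their lengths proves the claim.

*Step 2: $s_{n+m}\le Ks_ns_m$.* An $(n+m)$-cylinder $J\in\mathcal C(x,e)$ is determined by the $m$-cylinder $J'=F^nJ$ and the $n$-cylinder $V\supset J$. Here
$$J'\in\mathcal C(x,e),\qquad V\in\mathcal C(x,e-\operatorname{ord}J'),\qquad |J|\le K|V||J'|/|Y|.$$
Sum first over $V$ and then over $J'$.

Steps 1 and 2 give $s_{n+n_0}\le s_n/2$. Hence
$$s_n\le2^{-\lfloor n/n_0\rfloor}\le2\theta^n,\qquad\sum_{n\ge0}s_n\le2n_0.$$

*Step 3: closing the induction.* Let $W\in\mathcal C(x,e)$ have rank $n+1$, where $e\le N$ and $W$ need not lie in $Y$. It is determined by the $n$-cylinder $FW$ of the same chain and the good pull-back $V\supset W$ of rank one. We have $|W|\le K|V||FW|/|Y|$, and the possible $V$ are disjoint subintervals of $I$. So the members of positive order have total length at most $K\sum_ns_n\le2Kn_0$.

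Now let $W$ be good of order $N+1$. The intervals $fW,\dots,f^NW$ belong to a chain with $e=N$, so $\sum_{i\le N}|f^iW|\le S$. By (F1) and the choice of $\varepsilon_0$, the distortion on $W$ is at most $K$. This completes the induction and proves part 2.

Finally, let $H\subset Y$ be an interval. It is $(\xi|Y|/|H|)$-well inside $\hat Y$, and
$$\sum_{i<\operatorname{ord}W}|f^i(gH)|\le KS|H|/|Y|.$$
By (F1), the oscillation of $\log|g'|$ on $H$ is at most $(2/\xi+K\log2)|H|/|Y|$. ∎

## 5. A first entry gives a definite chance of a good time

For $y\in Y$, let $d(y)=\operatorname{dist}(y,\partial Y)$ and
$$D_\varepsilon(y)=\big(y-\varepsilon d(y),\ y+\varepsilon d(y)\big).$$

**Lemma 5.1.** *For each $\varepsilon\in(0,1)$ there are $\kappa>0$ and $L\in\mathbb N$ with the following property. For every $y\in Y$ there is a cylinder $V$ of positive order such that $\hat V\subset D_\varepsilon(y)$, $|V|\ge\kappa|D_\varepsilon(y)|$, and at most $L$ of the intervals $f^iV$, $0\le i\le\operatorname{ord}V$, meet $Y$.*

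*Proof.* By $(*)$, every open interval in $X$ contains $\hat W$ for some good $W$ of positive order. By compactness, finitely many such $W$ suffice for all intervals longer than a given constant. This settles the case in which $d(y)$ is bounded below.

Let $y$ be close to an endpoint $a$ of $Y$, and let $T$ be the interval from $a$ to $a+2(y-a)$. The orbit of $a$ is finite, contains no critical point, and lands on the repelling orbit $O$. At all positive times it stays at distance at least $\xi|Y|$ from $Y$.

Fix a small $r>0$, and let $j$ be the first time at which $|f^jT|\ge r$. The lengths grow exponentially up to time $j$, so $f^j|_T$ is a diffeomorphism whose distortion is bounded independently of $y$. Moreover, $fT,\dots,f^jT$ miss $Y$.

The length of $f^jD_\varepsilon(y)$ is therefore bounded below. So it contains $\hat W$ for some $W$ in a fixed finite family. Take $V=(f^j|_T)^{-1}W$. ∎

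Let $J$ be a cylinder, and suppose the orbit of $x$ first enters $J$ at time $t\ge0$. The component $U$ of $f^{-t}J$ containing $x$ is an *entry domain* of $J$. It is a pull-back of order $t+\operatorname{ord}J$.

Let $U_i$ be the component of $f^{-(t-i)}J$ containing $f^ix$. By (G1), every point of $U_i$ first enters $J$ at time $t-i$. Hence $U_0,\dots,U_t$ are pairwise disjoint, and distinct entry domains of $J$ are disjoint.

**Proposition 5.2.** *There are $\eta>0$ and $L\in\mathbb N$ such that the following holds for every entry domain $U$ of every cylinder $J$. On a subset of $U$ of measure at least $\eta|U|$, each point $x$ has a good time $s>\operatorname{ord}U$ with*
$$\#\{i:\ \operatorname{ord}U\le i\le s,\ f^ix\in Y\}\le L.$$

*Proof.* Let $G=f^{\operatorname{ord}J}\circ f^t:U\to Y$. Each critical point of $f$ lies in at most one $U_i$. So $G$ has at most $2^b$ intervals of monotonicity, and its set $\Sigma$ of critical values has at most $b$ elements.

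Let $\varepsilon<1/8$. Call $x\in U$ *exceptional* if $D_{2\varepsilon}(Gx)$ meets $\Sigma$. In that case $Gx\in D_{4\varepsilon}(v)$ for some $v\in\Sigma$.

Each $D_{4\varepsilon}(v)$ is $1/(16\varepsilon)$-well inside $Y$, so its preimage in $J$ is $1/(16K\varepsilon)$-well inside $J$. By Lemma 2.2, the exceptional set is covered by at most $b2^b$ intervals whose lengths, relative to $|U|$, tend to zero with $\varepsilon$, uniformly in $J$ and $U$. Fix $\varepsilon$ so that the exceptional set always has measure at most $|U|/2$. Take $\kappa$ and $L$ from Lemma 5.1.

Let $x$ be non-exceptional. The component of $G^{-1}D_{2\varepsilon}(Gx)$ containing $x$ is mapped diffeomorphically onto $D_{2\varepsilon}(Gx)$. Let $T_x$ be the preimage of $D_\varepsilon(Gx)$ in that component. The distortion of $G$ on $T_x$ is at most a uniform constant $K_1$. This follows from Proposition 4.1 for $f^{\operatorname{ord}J}$, and from (F1) and disjointness for $f^t$.

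Let $V\subset D_\varepsilon(Gx)$ be the cylinder given by Lemma 5.1. Its preimage in $T_x$ is a good pull-back of order $s=\operatorname{ord}U+\operatorname{ord}V$. It has length at least $\kappa|T_x|/K_1$, and all its points have the required property.

By the Vitali covering lemma, some disjoint family of the intervals $T_x$ has total length at least $|U|/10$. Take $\eta=\kappa/(10K_1)$. ∎

**Corollary 5.3.** *Almost every point of $X$ has infinitely many good times. The map $F:Y\to Y$ has an ergodic invariant probability $\nu=\rho\lambda$ with $\log\rho$ Lipschitz.*

*Proof.* Suppose $x$ has a dense orbit in $X$. Then it enters arbitrarily short cylinders, so by Lemma 2.1 it lies in arbitrarily short entry domains. By Proposition 5.2, it is not a density point of the set of points without a good time. That set is therefore null in $X$. The first assertion follows from (G3).

Thus $F$ is defined a.e. on $Y$ and has full branches. By Proposition 4.1, its $n$-cylinders have length at most $2\theta^n|Y|$, and the inverse branches of all its iterates have uniformly Lipschitz $\log|g'|$. The second assertion is now the classical folklore theorem for Markov maps [MS, §V.2]. ∎

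We discard the null set of points with only finitely many good times. Define
$$\mu(E)=\int_Y\#\{0\le t<\tau(x):f^tx\in E\}\,d\nu(x).\tag{2}$$
The measure $\mu$ is absolutely continuous and carried by $X$. It is $f$-invariant because $\nu$ is $F$-invariant.

## 6. The measure is σ-finite

Say that $x\in Y$ *crosses* a cylinder $J$ if $f^tx\in J$ for some $t\ge0$ with $t+\operatorname{ord}J<\tau(x)$. For $n\ge1$, let $\Phi_n(x)$ be the total length of the $n$-cylinders crossed by $x$, each counted once.

**Proposition 6.1.** $\displaystyle\int_Y\Phi_n\,d\lambda\le 2L\eta^{-1}\theta^n.$

*Proof.* Fix an $n$-cylinder $J$, and let $E_J$ be the set of points that cross it. Let $x\in E_J$, and let $U$ be the entry domain of $J$ containing $x$. Then $\tau(x)>\operatorname{ord}U$. By (G1), $U\subset Y$ and $\tau>\operatorname{ord}U$ throughout $U$. Thus $E_J$ is, up to a null set, a disjoint union of entry domains.

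For $x\in Y$, let $\mathcal E(x)$ consist of the last $L$ times $e<\tau(x)$ with $f^ex\in Y$, or of all such times if there are fewer. Put
$$E_J^*=\{x\in Y:\ J\in\mathcal C(x,e)\text{ for some }e\in\mathcal E(x)\}.$$

Let $U\subset E_J$ be an entry domain, and let $x\in U$ have a good time $s$ as in Proposition 5.2. Then $\operatorname{ord}U<\tau(x)\le s$, so $\operatorname{ord}U\in\mathcal E(x)$. Since $J\in\mathcal C(x,\operatorname{ord}U)$, we get $x\in E_J^*$. Summing over $U$ gives $\lambda(E_J^*)\ge\eta\lambda(E_J)$. Therefore
$$\int_Y\Phi_n\,d\lambda=\sum_J|J|\,\lambda(E_J)\le\eta^{-1}\int_Y\sum_J|J|\,1_{E_J^*}\,d\lambda.$$
For each $x$, the cylinders that contribute to the last integrand lie in at most $L$ chains. By Proposition 4.1, the integrand is at most $2L\theta^n$. ∎

A *visit* is a pair $(x,t)$ with $x\in Y$, $0\le t<\tau(x)$ and $f^tx\in Y$. By (G2), there is a unique $d\ge1$ with
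$$t+\tau_d(f^tx)=\tau(x).$$
We call $d$ the *depth* of the visit. The next proposition says that a deep visit either belongs to a rare excursion or takes place in a small set.

**Proposition 6.2.** *There are measurable sets $R_d,B_d\subset Y$, for $d\ge3$, with $\lambda(R_d)+\lambda(B_d)\le C\theta^{d/2}$, such that every visit $(x,t)$ of depth $d$ satisfies*
$$x\in R_d\quad\text{or}\quad f^tx\in B_d.$$

*Proof.* Put $n=d-2$ and $R_d=\{\Phi_n>\theta^{n/2}\}$. Proposition 6.1 and Markov's inequality give the bound on $\lambda(R_d)$.

For a critical point $c$ and an $n$-cylinder $J$, let
$$e_c(J)=\operatorname{ord}J+\min\{j\ge0:f^jc\in J\},$$
with $e_c(J)=\infty$ if the orbit of $c$ misses $J$. When $e_c(J)<\infty$, let $m_c(J)$ be the total length of the $n$-cylinders $J''$ with $e_c(J'')\le e_c(J)$.

Let $B_d$ be the union of the $n$-cylinders $J$ such that, for some $c$, we have $e_c(J)<\infty$ and $m_c(J)\le\theta^{n/2}$. For a fixed $c$, any finite family of these cylinders has total length at most $\theta^{n/2}$, as one sees by considering its member with the largest $e_c$. Hence $\lambda(B_d)\le b\theta^{n/2}$.

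Let $(x,t)$ have depth $d$. Let $J\supset J'$ be the $n$-cylinder and the $(n+1)$-cylinder containing $f^tx$. Let $P\supset P'$ be the pull-backs containing $x$ of orders $t+\operatorname{ord}J$ and $t+\operatorname{ord}J'$. Both orders are positive and smaller than $\tau(x)$, so $P'$ is not good.

Hence there are $x'\in\hat P'$ and $0\le s<\operatorname{ord}P'$ such that $c=f^sx'$ is critical. Since $f^t\hat P'\subset\hat J'$ and $J'$ is good, we must have $s<t$. By (G1), $x'\in P$. So $f^{t-s}c\in J$, and
$$s+e_c(J)\le\operatorname{ord}P.$$

Let $J''$ be any $n$-cylinder with $e_c(J'')\le e_c(J)$, and let $j$ be the first entry time of $c$ to $J''$. Then $x'$ lies in a component $P''$ of $f^{-(s+j)}J''$. This is a pull-back of order
$$s+e_c(J'')\le\operatorname{ord}P<\tau(x).$$
It meets $P$, so by (G1) it contains $P$, and hence $x$. Thus $x$ crosses $J''$.

We conclude that $\Phi_n(x)\ge m_c(J)$. If $x\notin R_d$, then $m_c(J)\le\theta^{n/2}$, and so $f^tx\in J\subset B_d$. ∎

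**Theorem 6.3.** *The measure $\mu$ is σ-finite.*

*Proof.* For $N\ge2$ and an $N$-cylinder $J$, put
$$A=A(N,J)=\{y\in J:\ y\notin B_i\text{ and }F^{i-1}y\notin R_i\text{ for all }i>N\}.$$
The measure $\nu$ is $F$-invariant and comparable to $\lambda|_Y$. By Proposition 6.2 and the Borel–Cantelli lemma, these countably many sets cover almost all of $Y$. We show that each has finite $\mu$-measure.

*Claim. For every $x\in Y$ and $d\ge1$, at most $\operatorname{ord}J$ visits $(x,t)$ of depth $d$ satisfy $f^tx\in A$.*

Let $t$ be the first such time and put $y=f^tx$. Let $t'\ge t$ be any such time and put $y'=f^{t'}x$. Since $t'<\tau(x)=t+\tau_d(y)$, there is $i\in\{1,\dots,d\}$ with
$$\tau_{i-1}(y)\le t'-t<\tau_i(y).$$
Put $w=F^{i-1}y$ and $r=t'-t-\tau_{i-1}(y)$. Then $(w,r)$ is a visit and $f^rw=y'$. Let $j$ be its depth.

By the definition of depth, $t'+\tau_j(y')=t+\tau_i(y)$. Applying $F$ a further $d-i$ times gives
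$$t'+\tau_{j+d-i}(y')=t+\tau_d(y)=\tau(x).$$
Since $(x,t')$ has depth $d$, it follows that $j=i$.

If $i>N$, then Proposition 6.2 applied to $(w,r)$ gives $F^{i-1}y\in R_i$ or $y'\in B_i$. Both are impossible, because $y,y'\in A$. Hence $i\le N$, and $t'-t<\tau_N(y)=\operatorname{ord}J$. This proves the claim.

For $d>N$ the set $A$ misses $B_d$. So a visit $(x,t)$ of depth $d$ with $f^tx\in A$ can occur only if $x\in R_d$. Splitting (2) according to depth gives
$$\mu(A)\le\operatorname{ord}J\cdot\Big(N+\sum_{d>N}\nu(R_d)\Big)<\infty.$$

Almost every point of $X$ enters $Y$. So the sets $f^{-m}A(N,J)$ cover almost all of $X$, and by invariance each has finite measure. ∎

## 7. Completion of the proof of Theorem A

Let $E\subset X$ have positive Lebesgue measure. By (F5), $\lambda(Y\cap f^{-m}E)>0$ for some $m$. Hence $\mu(E)=\mu(f^{-m}E)\ge\nu(f^{-m}E)>0$, and $\mu$ is equivalent to $\lambda|_X$.

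By ergodicity of $F$, almost every point of $Y$ visits $E$ infinitely often. The same then holds on the forward images of $Y$, and so on $X$. Thus $f|_X$ is conservative and ergodic. Uniqueness follows from (F6).

It remains to prove (1). Once σ-finiteness is known, this is a standard tower argument (compare [A, §3.7] and [BNT]), which we give in full. Let $G_0=Y$, and for $j\ge1$ let $G_j$ be the set of points of $Y$ for which $j$ is good. Put
$$u_j=\nu(G_j),\qquad w_j=\mathcal L^j(\rho1_{G_j}),\qquad a_n=\sum_{j<n}u_j,\qquad v_n=\sum_{j<n}w_j.$$
By Corollary 5.3, $a_n\to\infty$. Since $u_j\le1$, we have $a_{n-t}/a_n\to1$ for each fixed $t$.

The function $w_j$ is the sum of $(\rho\circ g)|g'|$ over the inverse branches $g$ onto the cylinders of order $j$. By Proposition 4.1, the probability densities $v_n/a_n$ on $Y$ have uniformly Lipschitz logarithms. They are therefore precompact in the uniform norm and bounded by $C\rho$.

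Let $\mathcal L_F$ be the transfer operator of $F$. Then $v_n=\sum_{i\ge0}\mathcal L_F^i(\rho1_{\{\tau_i<n\}})$, so
$$\mathcal L_Fv_n-v_n=\sum_{i\ge1}\mathcal L_F^i\big(\rho1_{\{\tau_{i-1}<n\le\tau_i\}}\big)-\rho.$$
The right side has $L^1$ norm at most $2$. Hence every limit of $v_n/a_n$ is an $F$-invariant probability density, and $v_n/a_n\to\rho$ uniformly.

Splitting each orbit segment at its last good time gives
$$\frac1{a_n}\sum_{k<n}\mathcal L^k\rho=\sum_{t<n}\mathcal L^t\Big(1_{\{\tau>t\}}\frac{v_{n-t}}{a_n}\Big).$$
By (2), $h=\sum_{t\ge0}\mathcal L^t(1_{\{\tau>t\}}\rho)$, and this sum is finite a.e. by Theorem 6.3. Dominated convergence in the index $t$ proves (1) for $\phi=\rho$. The ratio theorem in (F6) extends it to all $\phi\in L^1$. ∎

## 8. Proof of Theorem B

Let $\mathfrak C$ be the conservative part of $f$.

*Part 1.* Almost every $x\in\mathfrak C$ satisfies $x\in\omega(x)$. By (F3), up to a null set, $\mathfrak C$ is contained in the union of the periodic points and finitely many interval attractors. The map is conservative on each of these pieces, so the two sets agree up to a null set.

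On each interval attractor use Theorem A. On the set $P_q$ of points of minimal period $q$, use $\sum_{i<q}f^i_*(\lambda|_{P_q})$. The pieces are essentially disjoint, so the sum of these measures has the required properties.

*Part 2.* If $\lambda(\mathfrak C)>0$, apply part 1. Otherwise choose a small nondegenerate interval $H_0$ near the repelling periodic point. Let $H_{-1},H_{-2},\dots$ be its successive diffeomorphic preimages along the periodic orbit.

Put $m_0=\lambda|_{H_0}$. For $j>0$, put $m_j=f^j_*m_0$, and let $m_{-j}$ be the measure on $H_{-j}$ whose image under $f^j$ is $m_0$. Then $f_*m_j=m_{j+1}$ for all $j\in\mathbb Z$. So $m=\sum_{j\in\mathbb Z}m_j$ is invariant and absolutely continuous.

The terms with $j\ge0$ have a.e. finite total density, by (F6). The intervals $H_{-j}$ converge to the periodic orbit, so a.e. point lies in only finitely many of them. Hence $m$ is σ-finite.

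*Part 3.* As shown at the start of Section 3, a transitive map has only countably many periodic points, and some of them are repelling. If $\lambda(\mathfrak C)>0$, there is therefore an interval attractor. By transitivity it equals $I$, and Theorem A applies. Otherwise the measure $m$ from part 2 has positive density a.e. on $\bigcup_jf^jH_0$, which has full measure by (F5). ∎

## 9. An application to Li–Yorke tuples

Bruin and Oprocha [BO, §5] give a criterion for conservativity of Cartesian powers, assuming a first return map with full branches and bounded distortion. Theorem 6.3 gives an analogous criterion without that assumption, in terms of the numbers $u_n$ of Section 7.

**Corollary C.** *Suppose the interval attractor $X$ is a single interval on which $f$ is topologically mixing, and let $d\ge2$. The product $f_d=f\times\dots\times f$ on $X^d$ is conservative for Lebesgue measure if and only if $\sum_nu_n^d=\infty$. In that case almost every $d$-tuple has a dense orbit in $X^d$, and in particular is Li–Yorke.*

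*Proof.* Suppose the series diverges. Bounded distortion gives $\mathcal L^n\rho\ge w_n\ge C^{-1}u_n$ on $Y$. So $\sum_n(\mathcal L^n\rho)^{\otimes d}$ diverges a.e. on $Y^d$, and hence on its forward images. By mixing, these cover almost all of $X^d$. By (F6), $f_d$ is conservative.

Conversely, suppose $f_d$ is conservative. Since $\mu$ is σ-finite, there is a positive $\phi\in L^1(\mu^{\otimes d})$, and $\sum_n\phi\circ f_d^n=\infty$ a.e.

Consider the tower $\{(x,t):x\in Y,\ 0\le t<\tau(x)\}$ over $F$, with its invariant measure $\nu\times\text{counting}$. By (2), the map $(x,t)\mapsto f^tx$ is a measure-preserving factor map onto $(X,\mu)$. So $\phi$ lifts to a positive integrable function on the $d$-th power of the tower, with a.e. divergent ergodic sums. By (F6), that power is conservative. Hence a.e. point of $Y^d$ has infinitely many times that are good for all its coordinates at once. The Borel–Cantelli lemma gives $\sum_nu_n^d=\infty$.

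In this case, let $E$ be the closed, forward invariant set of points whose orbits avoid a given nonempty open subset of $X^d$. Suppose $E\cap Y^d$ has positive measure. At the common good times, a.e. point of this set lies in shrinking rectangles that are mapped onto $Y^d$ with bounded distortion. The density theorem for rectangles with sides parallel to the axes then shows that $E$ has full measure in $Y^d$. As $E$ is closed, it contains $Y^d$, which contradicts mixing.

So a.e. point of $Y^d$ has a dense orbit. Taking forward images gives the same conclusion on $X^d$. ∎
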